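\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\FF}{\mathbf F}
\newcommand{\ixp}{\operatorname{ixp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Parabolic renormalization in all degrees]{The fixed points of parabolic renormalization in finite and infinite degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

H.~Inou and M.~Shishikura \cite{IS} found a solution of the equation
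$$\cP(f_*)=f_*$$
which attracts $z+z^2$ under the parabolic renormalization operator $\cP$. O.~Lanford and M.~Yampolsky \cite{LY} introduced a $\cP$-invariant class $\mathbf P_0$ of maps whose maximal domains are Jordan, and placed $f_*$ in it. They conjectured that $f_*$ attracts all of $\mathbf P_0$, and that it is the only solution in a suitable class.

These maps have one singular value in the immediate parabolic basin, and degree $d=2$ on that basin. The natural range of the problem is $2\le d\le\infty$, represented by $(1+z/d)^d-1$ and by $e^z-1$. For finite $d$, uniqueness and exponential convergence follow from the contraction argument of \cite{IS}. It applies to the invariant classes built in \cite{IS} for $d=2$, by Yang \cite{Ya} for $d=3$, and by Ch\'eritat \cite{Ch} for every finite $d$. Other rotation numbers and several critical points are studied in \cite{Ka,DLL,CR}. To our knowledge, neither uniqueness nor convergence was known for $d=\infty$.

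We settle the whole range. For each $d$ we work in a compact class $\FF_d$, with no condition on the boundary of the domain; up to normalization, $\FF_2$ contains $\mathbf P_0$. We prove that $\cP$ has exactly one fixed point $f_{*,d}$ in $\FF_d$, and that it attracts the entire class (Theorem~\ref{main}). In particular, the renormalizations of $e^z-1$ converge. The finite degrees, which are not new, come out of the same proof. We also show that $f_{*,d}\to f_{*,\infty}$.

In infinite degree the convergence is \emph{not} exponential. If $\delta_n$ is the largest distance from $\cP^n(f)$ to $f_{*,\infty}$ over $f\in\FF_\infty$, then for some $\kappa>0$ and all large $n$
$$e^{-n^{3/4}}\le\delta_n\le n^{-\kappa}$$
(Theorems~\ref{main} and \ref{slow}). Thus $\cP$ is not a strict contraction in any bounded metric dominating ours. We do not determine the exact order of $\delta_n$.

Finally, the Jordan property of the fixed point does not survive beyond degree two: for $3\le d\le\infty$, the domain of $f_{*,d}$ is not a Jordan domain (Theorem~\ref{pinch}). The statement of \cite{LY} for $d=2$ is neither used nor reproved here.

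We borrow several ideas. The contraction of the inclusion of the basin in the domain, and the deformation $\varphi(tz)/t$, are used in \cite{Ch}. An isoperimetric inequality is the source of contraction in \cite{IS}. Here it is applied to the area of the set of points which escape through many levels of renormalization. When $d=\infty$, the $m$-th level removes a fraction of order at least $1/m$ of this area, and this suffices because $\sum 1/m$ diverges. For unimodal maps, limits of fixed points as the criticality grows were constructed by Levin and \'Swi\c{a}tek \cite{LS}.

\section{Parabolic maps with one singular value}

We write $\ixp(w)=e^{2\pi iw}$ and $\DD_r=\{|z|<r\}$. Hyperbolic metrics have curvature $-1$. Unless stated otherwise, constants, including those implied by $\asymp$, depend only on $d$.

\subsection{Definition of $\FF_d$}
Let $f(z)=z+az^2+\cdots$, $a\ne0$, be analytic on an open subset of $\CC$, with immediate basin $A=A_f$. Let $\Phi:A\to\CC$ be the attracting Fatou coordinate. Let $\Psi$ be the inverse of the repelling one, extended by $\Psi(w+1)=f(\Psi(w))$ for as long as orbits are defined. We refer to \cite{Sh,LY} for the local theory, and to \cite{Sh} for the continuous dependence of these maps on $f$.

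We call $f$ \emph{unisingular of degree $d$} if $A$ is simply connected, $f:A\to A$ has exactly one singular value $v$, and the covering over $A\setminus\{v\}$ has degree $d\in\{2,3,\dots,\infty\}$. Normalize $\Phi(v)=0$. Put $h_f=\Phi\circ\Psi$ on the component of $\Psi^{-1}(A)$ containing an upper half-plane. The parabolic renormalization is given by
$$\cP f\circ\ixp=\ixp\circ h_f,\qquad \cP f(0)=0,$$
with $\Psi$ normalized so that $(\cP f)'(0)=1$. This differs from the convention of \cite{LY} by a linear conjugacy.

The model on the unit disk is
$$B(z)=\Big(\frac{z+a_d}{1+a_dz}\Big)^d,\quad a_d=\frac{d-1}{d+1},\qquad\text{or}\qquad B(z)=\exp\Big(2\,\frac{z-1}{z+1}\Big)\ \text{ if }d=\infty.$$
It has the singular value $0$ in $\DD$, and a parabolic point at $1$ with two attracting petals. Take $\Phi_B:\DD\to\CC$ with $\Phi_B(0)=0$. Take a repelling parametrization $\Psi_B$ which sends $\HH$ to $\DD$ and respects the reflections in $\RR$ and $\partial\DD$. Define $h=\Phi_B\circ\Psi_B$ on $\HH$, and $H:\DD\to\CC$ by $H\circ\ixp=\ixp\circ h$. The only zero of $H$ is a simple one at $0$.

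We use the following universality theorem. It goes back to \cite{Sh,LY} for $d=2$; see \cite{Ch} and \cite[\S1]{CL} for all $d\le\infty$.

\begin{thm}\label{univ}
If $f$ is unisingular of degree $d$, then $f|_A$ is conformally conjugate to $B|_\DD$. Moreover $\cP f=H\circ\varphi^{-1}$, where $\varphi$ is a conformal map of $\DD$ onto the domain of $\cP f$ with $\varphi(0)=0$.
\end{thm}

\begin{defn}
The class $\FF_d$ consists of the maps $f=H\circ\varphi_f^{-1}$ on $W_f=\varphi_f(\DD)$, where $\varphi_f:\DD\to\CC$ is univalent, $\varphi_f(0)=0$ and $\varphi_f'(0)=H'(0)$. We set
$$\dist(f,g)=\max_{|z|\le1/2}|\varphi_f(z)-\varphi_g(z)|.$$
\end{defn}

By the theorems of Koebe and Vitali, $\FF_d$ is compact, and convergence in $\FF_d$ is locally uniform convergence of $\varphi_f$. The paths $\varphi_f(tz)/t$ show that $\FF_d$ is connected.

\subsection{Covering properties}
The facts in this subsection are standard for finite $d$. We give proofs which include $d=\infty$.

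Inverse branches of $\Psi$ will be continued as follows. Suppose that $\eta_k$, $k\le0$, is a normal family on a connected surface $U$, that $f\circ\eta_k=\eta_{k+1}$, and that $\eta_k=\Psi(\eta+k)$ for some germ $\eta$. By Vitali's theorem, $\eta_k$ tends to the parabolic point locally uniformly as $k\to-\infty$. Compact sets are thus eventually sent into the repelling petal, and so $\eta$ extends to $U$. We call this the \emph{continuation principle}.

\begin{lem}\label{cover}
Let $f$ be unisingular of degree $d$, or let $f=B$ and $A=\DD$.
\begin{itemize}
\item[(a)] The inverse of $\Phi$ on a petal extends to a univalent map $\chi=\chi_f:\CC\setminus(-\infty,-1]\to A$ with $\chi(0)=v$.
\item[(b)] The map $h_f$ is a covering over $\CC\setminus\ZZ$. On each component of $h_f^{-1}(\DD)$, either $h_f$ is univalent, or it covers $\DD\setminus\{0\}$ with degree $d$ and $\Psi=\chi\circ h_f$.
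\end{itemize}
\end{lem}

\begin{proof}
(a) While $\chi$ omits $v$, the equation $f(\chi(w))=\chi(w+1)$ extends it one unit further to the left. By Liouville's theorem this cannot go on forever, so $\chi$ takes the value $v$. Since $\Phi\circ\chi=\mathrm{id}$, it does so only at $0$, and the extension is obstructed only along the slit.

(b) Let $U$ be $\DD$, or a disk disjoint from $\ZZ$. Let $\eta$ be a germ of $h_f^{-1}$ at a point of $U$, and put $\eta_k=\Psi(\eta+k)$. Then $\Phi\circ\eta_k=\mathrm{id}+k$, and $\eta_k=\chi(\cdot+k)$ for large $k$. If $\eta_{k+1}$ extends to $U$ and omits $v$, then $\eta_k$ extends to $U$. The only possible obstruction is that $U=\DD$ and $\eta_0(0)=v$. In its absence, $\eta$ extends to $U$ by the continuation principle. In its presence $\eta_0=\chi$. The preimage $U'$ of $\chi(\DD)$ in $A$ is then simply connected and has degree $d$ over it. The earlier inverse branches extend to $U'$, so $\Psi(\cdot-1)$ identifies our component with $U'$.
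\end{proof}

Thus every $f\in\FF_d$ is a covering over $\CC\setminus\{0,1\}$.

\begin{prop}\label{inv}
Every $f\in\FF_d$ is unisingular of degree $d$, with $v=1$. The operator $\cP$ maps $\FF_d$ continuously into itself. If $P_f$ is the closure of the orbit of $1$, then $\Psi_f$ is a covering over $\CC\setminus P_f$.
\end{prop}

\begin{proof}
The argument for Lemma~\ref{cover}(a) shows that every attracting direction attracts the point $1$. Hence $f''(0)\ne0$ and $1\in A$. Since $W_f$ is simply connected, so is each component of the preimage of a simply connected plane domain. Therefore $A$, an increasing union of pullbacks of a petal, is simply connected. It follows that a small disk about $1$ has connected preimage in $A$. Its degree is $1$ or $d$ by Lemma~\ref{cover}(b), and degree $1$ would let $\chi$ extend to $\CC$.

Invariance now follows from Theorem~\ref{univ}. Continuity follows from that of the Fatou coordinates and from Vitali's theorem. The last assertion is the continuation principle, applied to inverse branches of iterates of $f$, which omit $P_f$.
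\end{proof}

By compactness, the following hold uniformly in $f\in\FF_d$. The set $\varphi_f^{-1}(P_f)$ lies in a fixed disk $Z=\overline{\DD_{r_0}}$, with $3/4\le r_0<1$. The basin $A_f$ contains a sector of fixed radius and opening about the attracting direction. There is $y_0>0$ such that
\begin{equation}\label{sepal}
\Psi_f(w)\in A_f\cap\varphi_f(\DD_{1/2})\qquad\text{whenever }|\Im w|\ge y_0.
\end{equation}
Put $R_0=e^{2\pi y_0}$, and call $f$ \emph{confined} if $W_f\subset\DD_{R_0}$. Every $\cP f$ with $f\in\FF_d$ is confined. Otherwise its simply connected domain would contain $\{|z|\ge R_0\}$ by \eqref{sepal}, and would be all of $\CC$.

\subsection{The principal tract}
The germ $E=\ixp\circ\Phi_B$ at $0$ is conformal, and $E(0)=1$. Set $S_f=E^{-1}\circ\chi_f\circ\Phi_B$. The map $\chi_f$ is univalent on $\{\Re w>-1\}$ and omits $0$, so Koebe's theorem gives $|\chi_f'(0)|\le2$. Hence $|S_f'(0)|\le1/\pi$. Fix $x_0$ so large that, for all $f\in\FF_d$,
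$$D:=E(\{|u|<e^{-x_0}\})\subset\chi_f(\DD_{1/4})\cap\ixp(\DD_{1/4}),$$
and $|S_f(u)|\le|u|/e$ for $|u|\le e^{-x_0}$.

Exactly one component $T$ of $H^{-1}(D)$ satisfies $\varphi_f(T)\subset A_f$. For a given component this is an open condition on $f$. Since $\FF_d$ is connected, $T$ does not depend on $f$. Let $\tilde T\subset\HH$ be the lift of $T$ on which $|h+1|<1/4$. For finite $d$, the set $T$ is relatively compact in $\DD$.

We measure closeness to the unit circle by
$$M(z)=1/\log(1/|z|).$$
The function $\log M$ is $1$-Lipschitz in the hyperbolic metric of $\DD^*=\DD\setminus\{0\}$. For $\zeta=x+iy$ with $x>0$, put $N(\zeta)=|\zeta|^2/x$. Note that $N(\zeta)\ge|\zeta|$. Being convex and homogeneous of degree one, $N$ is subadditive.

\begin{lem}\label{tract}
Let $d=\infty$, and let $x_0$ be large. There is a map $\omega$, conformal near $\infty$, such that $\tilde T=\omega(\{x>x_0\})$. The map $\beta=\ixp\circ\,\omega$ satisfies $H(\beta(\zeta))=E(e^{-\zeta})$, and on $\{x\ge x_0/2\}$
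\begin{equation}\label{beta}
M(\beta(\zeta))\asymp N(\zeta),\qquad
|\beta(\zeta)-\beta(\zeta')|\asymp\frac{|\zeta-\zeta'|}{|\zeta\zeta'|}.
\end{equation}
\end{lem}

\begin{proof}
In the coordinate $\zeta=2(1-z)/(1+z)$ we have $B(z)=e^{-\zeta}$, and $B$ is conjugate to $2\tanh(\zeta/2)$. By the proof of Lemma~\ref{cover}(b), $\zeta\circ\Psi_B$ maps $\tilde T$ conformally onto $\{x>x_0\}$. Let $\omega$ be the inverse. The singular orbits of $2\tanh(\zeta/2)$ lie in the invariant interval $[-2,2]$. By the continuation principle, $\omega$ extends conformally to $\{|\zeta|>2\}\cup\{\infty\}$. By symmetry it sends the imaginary axis into $\RR$. Thus $\beta$ is a conformal function of $1/\zeta$ near $0$, and $\Im\omega\asymp\Re(1/\zeta)$. This gives \eqref{beta}.
\end{proof}

When $d=\infty$, we use $\zeta=\beta^{-1}$ as a coordinate on $T$.

\section{The geometry of one renormalization step}

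Let $f\in\FF_d$. Let $\tilde\varphi:\HH\to\CC$ be the lift of $\varphi_{\cP f}$ by $\ixp$ for which $h_f\circ\tilde\varphi=h$. Define
$$\Theta=\Theta_f=\varphi_f^{-1}\circ\Psi_f\circ\tilde\varphi:\HH\to\varphi_f^{-1}(A_f)\subset\DD^*,$$
so that $\Phi_f\circ\varphi_f\circ\Theta=h$. We call $\Theta(w)$ an \emph{$f$-successor} of $\ixp(w)$. It is \emph{principal} if $w\in\tilde T$. A \emph{chain} is a sequence in which each point is a successor of the one before, for some map in $\FF_d$. The purpose of this section is to prove:

\begin{prop}\label{chains}
For every $r<1$ there is $C=C(d,r)$ such that each chain $z_0,\dots,z_m$ with $|z_0|\le r$ satisfies
$$M(z_m)\le C\ \text{ if }d<\infty,\qquad M(z_m)\le C(m+1)\ \text{ if }d=\infty.$$
\end{prop}

We begin with two lemmas.

\begin{lem}\label{contr}
The map $\Theta:\HH\to\DD^*$ does not expand hyperbolic metrics. At points $w$ with $\Theta(w)\notin T$, it contracts them by a uniform factor $\lambda<1$.
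\end{lem}

\begin{proof}
The first claim is the Schwarz lemma. For the second, it suffices to consider the inclusion $A_f\to W_f\setminus\{0\}$ at a point $z\notin\varphi_f(T)$. We have $f(z)\notin D$. So there is a loop at $f(z)$, of bounded hyperbolic length in $\CC\setminus\{0,1\}$, which winds once around $0$. It must leave $A_f$, which is simply connected and omits $0$. Its lift from $z$ also leaves $A_f$, and has bounded length in $W_f\setminus\{0\}$. In the universal cover of $W_f\setminus\{0\}$, the basin therefore lifts into the complement of a point at bounded distance from $z$. This gives the uniform contraction.
\end{proof}

By \eqref{sepal} and Koebe's theorem, there is $y_1$ with $|\Theta(w)|\le1/2$ for $\Im w\ge y_1$. A point $w$ below this height is joined to it by a vertical segment of length $\log(2\pi y_1M(\ixp w))$. Hence every successor $z'$ of $z$ satisfies
\begin{equation}\label{crude}
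M(z')\le C_1\max(1,M(z)).
\end{equation}

\begin{lem}\label{princ}
A successor of a point of $T$ lies in $T$ if and only if it is principal. If $d=\infty$, the principal successor of $\zeta$ is $\zeta+c_f(\zeta)$, where
$$c_f(\zeta)=c_f+O(e^{-x}),\qquad \Re c_f(\zeta)\ge1,\qquad |c_f(\zeta)|\le C.$$
\end{lem}

\begin{proof}
If $\Theta(w)\in T$, then $h(w)+1=\Phi_f(H(\Theta(w)))\in\DD_{1/4}$. This excludes $w\in\tilde T+j$ for $j\ne0$. If $w\in\tilde T$, Lemma~\ref{cover}(b) gives
\begin{equation}\label{chi}
H(\Theta(w))=\chi_f(h(w)+1).
\end{equation}
So $H(\ixp w)=E(u)$ implies $H(\Theta(w))=E(S_f(u))\in D$, and thus $\Theta(w)\in T$. For $d=\infty$ we obtain $c_f(\zeta)=-\log(e^\zeta S_f(e^{-\zeta}))$ for some branch of the logarithm. The branch is uniformly bounded, by \eqref{crude} and \eqref{beta} at $\zeta=x_0+1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{chains}]
Choose $R$ with $C_1e^{-(1-\lambda)R}\le1$, and let $s$ be large. Suppose that $z=\ixp w$ has $M(z)\le s$, and put $z'=\Theta(w)$. If the vertical segment used for \eqref{crude} is absent or shorter than $R$, then $M(z')\le s$. Otherwise consider its last $R$ units. If their image avoids $T$, Lemma~\ref{contr} improves \eqref{crude} to $M(z')\le s$. If not, $z'$ is within distance $R$, in $\DD^*$, of a point of $T$ at which $M\le C_1s$.

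For finite $d$, the last case also gives $M(z')\le s$, because $T\Subset\DD$. So $\{M\le s\}$ is closed under taking successors, and we are done.

Let $d=\infty$. By \eqref{beta} there is $K$ such that $M\le C_1s$ implies $N\le Ks$ on $T$. Let $V(s)$ be the union of $\{M\le s\}$ and the set of points within distance $R$ of a point of $T\cap\{N\le Ks\}$. We have shown that successors of points of $\{M\le s\}$ lie in $V(s)$.

Now let $z=\ixp w$ be within $R$ of $\beta(\zeta)\in T$, where $N(\zeta)\le Ks$. Then $\Theta(w)$ is within $R$ of $\Theta(\omega(\zeta)+j)$ for some $j\in\ZZ$. If $j=0$, the latter point lies in $T$, and
$$N(\zeta+c_f(\zeta))\le Ks+C$$
by subadditivity. If $j\ne0$, join $x_0+1$ to $\zeta$ by a geodesic of the half-plane $\{x>2\}$. It stays in $\{x>x_0\}$ and has length at most $\log(Ks)+C$. Its image under $\Theta(\omega(\cdot)+j)$ avoids $T$, and starts at a point with $M\le C$. Lemma~\ref{contr} gives $M(\Theta(w))\le Cs^\lambda\le s$.

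Thus there is a constant $b$ such that, for all large $s$, successors of points of $V(s)$ lie in $V(s+b)$. Since $V(s)\subset\{M\le Cs\}$, the proposition follows.
\end{proof}

\section{Convergence to the fixed point}

\begin{thm}\label{main}
For every $2\le d\le\infty$, the operator $\cP$ has exactly one fixed point $f_{*,d}$ in $\FF_d$. There are $\theta<1$ and $\kappa>0$ such that
$$\delta_n:=\sup_{f\in\FF_d}\dist(\cP^nf,f_{*,d})\le
\begin{cases}\theta^n,&d<\infty,\\ n^{-\kappa},&d=\infty,\end{cases}$$
for all large $n$. In particular, $\cP^nf\to f_{*,d}$ for every unisingular map $f$ of degree $d$.
\end{thm}

\subsection{Deformations outside the domain}
Let $f\in\FF_d$, and let $\mu$ be a Beltrami coefficient vanishing on $W_f$. Let $F^\mu$ be the quasiconformal map with coefficient $\mu$ which fixes $0$ and $\infty$ and has derivative $1$ at $0$. Then $f^\mu:=f\circ(F^\mu)^{-1}$ belongs to $\FF_d$. Define $\Lambda\mu$ by
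$$(\ixp^*\Lambda\mu)(w)=\sum_{j\in\ZZ}(\Psi_f^*\mu)(w+j),$$
where undefined terms are zero. An orbit leaves $W_f$ at most once, so $\|\Lambda\mu\|_\infty\le\|\mu\|_\infty$. Also, $\Lambda\mu$ vanishes outside $\overline{\DD_{R_0}}\setminus W_{\cP f}$. The usual pullback argument gives:

\begin{lem}\label{pull}
$\cP(f^\mu)=(\cP f)^{\Lambda\mu}$.
\end{lem}

\begin{proof}
Put $\hat\mu=\sum_{j\ge0}(f^j)^*\mu$. For $|t|<1/\|\mu\|_\infty$, let $J_t$ have coefficient $t\hat\mu$ and fix $0,1,\infty$. Lift this holomorphic motion to a motion $\hat J_t$ of $W_f\setminus f^{-1}\{0,1\}$ within itself, with $f\circ\hat J_t=J_t\circ f$. Extended by the identity, $\hat J_t$ is a holomorphic motion of the sphere. It is therefore quasiconformal, with coefficient $t\hat\mu$ on $W_f$ and $0$ almost everywhere else.

Comparing coefficients gives $J_t=a(t)\,F^{t\mu}\circ\hat J_t$ with $a(t)$ holomorphic. Hence $J_t$ conjugates $f$ to $z\mapsto f^{t\mu}(z/a(t))$. The fixed point remains neither attracting nor repelling, so $|a(t)|=1$, and $a(t)\equiv1$.

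The conjugacy $J_1$ is conformal on $A_f$ and fixes $1$, so it respects $\Phi$. On the repelling cylinders it induces a quasiconformal map $J$ with coefficient $\Lambda\mu$, fixing $0$ and $\infty$, such that $\cP(f^\mu)\circ J=\cP f$. This forces $J'(0)=1$.
\end{proof}

\subsection{The area of the escaping set}
Fix $n\ge1$ and a confined map $f_0\in\FF_d$. Put $f_k=\cP^kf_0$, and give the index $k$ to the objects attached to $f_k$. Define densities by $\rho_n=1$ and
\begin{equation}\label{rho}
\rho_k(z)=\sum_{\Psi_k(w)=z}\rho_{k+1}(\ixp w)\Big|\frac{\ixp'(w)}{\Psi_k'(w)}\Big|^2,
\end{equation}
ignoring a countable set of points. Put $Z_n=Z$, and let $Z_k$ be the union of $Z$ and the $f_k$-successors of points of $Z_{k+1}$. By Proposition~\ref{chains},
$$Z_k\subset\{M\le s_{n-k}\},\qquad\text{where }
s_m=\begin{cases}C,&d<\infty,\\ C(m+1),&d=\infty.\end{cases}$$
The set $O_k=\CC\setminus\varphi_k(Z_k)$ avoids $P_k$. If $\Psi_k(w)\in O_k$, then $\ixp w\in O_{k+1}$, and $|\Im w|<y_0$ by \eqref{sepal}.

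Consider the open set
$$G_k=\{z\in W_k\setminus A_k:\ f_k(z)\in A_k\text{ or }|f_k(z)|>R_0\},$$
and the area integrals
$$a_k=\int_{\overline{\DD_{R_0}}\setminus W_k}\rho_k,\qquad g_k=\int_{G_k}\rho_k.$$
An orbit $j\mapsto\Psi_k(w+j)$ visits $G_k\cup(\overline{\DD_{R_0}}\setminus W_k)$ at most once. It can do so only if $\ixp w\in\overline{\DD_{R_0}}\setminus W_{k+1}$, since otherwise it lies in $A_k$. The same holds for visits to $\CC\setminus W_k$. A change of variables gives
\begin{equation}\label{mass}
a_k+g_k\le a_{k+1},\qquad \int_{\CC\setminus W_k}\rho_k\le a_{k+1},\qquad a_n\le\pi R_0^2.
\end{equation}

\begin{lem}\label{harnack}
Let $u:\DD\to O_k$ be univalent. If $(\rho_k\circ u)|u'|^2$ is finite at one point, then it is finite everywhere. Its logarithm is then subharmonic and uniformly Lipschitz in the hyperbolic metric of $\DD$.
\end{lem}

\begin{proof}
This function is $\sum|u_n'|^2$, summed over all sequences of lifts
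$$u_k=u,\qquad \Psi_j\circ w_j=u_j,\qquad u_{j+1}=\ixp\circ\, w_j.$$
The lifts exist on all of $\DD$, because $u_j(\DD)\subset O_j$. Each $w_j$ takes values in the strip $|\Im w|<y_0$. It therefore maps hyperbolic balls of a fixed small radius to sets of diameter less than $1$. By induction, every $u_j$ is injective on these balls. By Koebe's theorem, the functions $\log|u_n'|$ are uniformly Lipschitz. The Lipschitz bound and logarithmic subharmonicity both pass to sums.
\end{proof}

By \eqref{mass} and connectedness, $\rho_k$ is finite outside $\varphi_k(\{M\le s_{n-k}\})$. Let $\sigma_k$ be the density of $\varphi_k^*(\rho_k|dz|^2)$ with respect to hyperbolic area in $\DD$. Then $\log\sigma_k$ is uniformly Lipschitz along paths in $\{M\ge2s_{n-k}\}$. The key estimate is the following.

\begin{prop}\label{key}
Let $0\le k<n$ and $s=s_{n-k}$. There is a Jordan curve $\Gamma\subset\{2s\le M\le Cs^2\}$ surrounding $0$ such that
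$$\int_{\operatorname{ext}\varphi_k(\Gamma)}\rho_k(z)\,|z|^{-2}\le Cs\,g_k.$$
\end{prop}

We first deduce the theorem from it.

\begin{proof}[Proof of Theorem~\ref{main}]
The proposition gives $a_k\le Cs_{n-k}g_k$. Together with \eqref{mass}, this yields
\begin{equation}\label{alpha}
\int_{\CC\setminus W_0}\rho_0\le\alpha_n:=\pi R_0^2\prod_{m=1}^{n-1}\Big(1+\frac1{Cs_m}\Big)^{-1}.
\end{equation}
The sequence $\alpha_n$ decays exponentially if $d<\infty$, and like a negative power of $n$ if $d=\infty$.

Fix $z_0\in\DD$, put $p=\varphi_n(z_0)$, and let
$$q_n(z)=-\frac{p^2}{\pi z^2(z-p)}.$$
Define $q_k$ from $q_{k+1}$ by \eqref{rho} without the absolute value. Lemma~\ref{pull}, the variation formula for the Beltrami equation, and a change of variables give
\begin{equation}\label{var}
\frac{d}{dt}\Big|_{t=0}\varphi_{\cP^n(f_0^{t\mu})}(z_0)=\int q_n\,\Lambda^n\mu=\int q_0\,\mu.
\end{equation}
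Here $\Lambda^n$ is the composition of the operators of $f_0,\dots,f_{n-1}$. The sums and integrals converge absolutely, since $q_n$ is bounded outside $W_n$. Now let $|z_0|\le1/2$. Then $|q_n|\le C$ on $O_n$. So $|q_0|\le C\rho_0$ on $O_0$, and $q_0$ is holomorphic in the interior of $O_0$.

Let $f$ be confined. Put $\varphi^t(z)=\varphi_f(tz)/t$ and $f^{[t]}=H\circ(\varphi^t)^{-1}$. These maps are confined by the Schwarz lemma, and $f^{[0]}$ does not depend on $f$. We estimate the derivative of $v_n(t)=\varphi_{\cP^n(f^{[t]})}(z_0)$ in two ways, applying the above to $f_0=f^{[t]}$.

By \cite{Sl}, a holomorphic motion over $\DD$ of any subset of the sphere extends to the sphere. Apply this to $\varphi^t$, keeping $\infty$ fixed. The velocity at time $t\in[0,1)$ is a vector field $\xi$ with $\xi\circ\varphi^t=\partial_t\varphi^t$. The coefficient $\mu=\bar\partial\xi$ vanishes on $\varphi^t(\DD)$ and has norm at most $1/(1-t^2)$. By \eqref{var} and \eqref{alpha},
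\begin{equation}\label{first}
|v_n'(t)|\le C\alpha_n/(1-t).
\end{equation}

For the second estimate let $t\ge1/2$ and $s=s_n$. Take a circle $\Gamma'=\{M=Cs^2\}$ at hyperbolic distance at least $1$ outside $\Gamma$. Its hyperbolic length is $O(s^2)$. By Proposition~\ref{key} and Lemma~\ref{harnack}, $\sigma_0\le Cs$ on $\Gamma'$. We also have
$$\Big|\frac{\partial_t\varphi^t}{(\varphi^t)'}\Big|=\frac1t\Big|z-\frac{\varphi^t}{(\varphi^t)'}\Big|\le\frac C{1-|z|},$$
so $\xi$ has hyperbolic norm $O(s^4)$ on $\varphi^t(\Gamma')$. At infinity, $q_0=O(|z|^{-3})$ by integrability, and $\xi=O(|z|\log|z|)$. Stokes' formula gives
\begin{equation}\label{second}
|v_n'(t)|=\frac12\Big|\oint_{\varphi^t(\Gamma')}q_0\,\xi\,dz\Big|\le Cs_n^7.
\end{equation}

For large $n$, use \eqref{first} where $1-t\ge\alpha_ns_n^{-7}$, and \eqref{second} elsewhere. Since $v_n$ is continuous at $t=1$,
$$\dist(\cP^nf,\cP^nf^{[0]})\le C\alpha_n\big(1+\log(s_n/\alpha_n)\big).$$
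All maps in $\cP(\FF_d)$ are confined. So the nested compact sets $\cP^{n+1}(\FF_d)$ have diameters tending to zero at the asserted rates. Their intersection is a single point, which is the unique fixed point.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}
We drop the index $k$ and put $G'=\varphi^{-1}(G)$. Balls, lengths and areas in $\DD$ are hyperbolic.

\begin{lem}\label{dense}
There is $R_1$ such that, if $z\in\DD\setminus T$ and $M(z)$ is large, then the ball of radius $R_1$ about $z$ meets $G'$ in a set of area at least $1/C$.
\end{lem}

\begin{proof}
The unit ball about $z$ has definite area outside $T$; for $d=\infty$ this follows from \eqref{beta}. By the Vitali covering lemma, it suffices to show that each $z\notin T$ with $M(z)$ large is the center of a ball, of bounded and possibly tiny radius, in which $G'$ has definite density.

This is trivial if $z\in G'$, which covers the cases $|H(z)|>R_0$ and $H(z)\in D$. Otherwise we find a univalent map $u:\DD\to\DD$ with $u(0)=z$ such that $u^{-1}(G')$ contains a disk of definite size within a fixed compact set. The theorems of Koebe and Schwarz then provide the ball.

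Let $\varepsilon<1$ be smaller than the radius of the attracting sector. The points of $\CC\setminus D$ with modulus between $e^{-20}\varepsilon$ and $R_0$ form a compact set. Cover it by finitely many simply connected domains in $\CC\setminus\{0,1\}$, each meeting $\{|w|>R_0\}$. If $H(z)$ is in this compact set, a branch of $H^{-1}$ on one of these domains gives $u$.

Suppose finally that $|H(z)|<e^{-20}\varepsilon$. The component $U\ni z$ of $H^{-1}(\DD_\varepsilon)$ does not contain $0$, because $M(z)$ is large. It is simply connected, so $\log H$ maps it conformally onto a half-plane. The attracting sector lifts to a $2\pi i$-periodic family of half-strips, each lying in $G'$ or in $\varphi^{-1}(A)$. We claim that at most one lies in $\varphi^{-1}(A)$. The inverse of $\log H$ on the disk of radius $20$ about $\log H(z)$ then gives $u$.

Assume that two of them do. Take a simple arc $\gamma\subset A$ from $0$ to $1$ which begins along the attracting direction. Take small closed disks $D_0$, $D_1$ about its ends, and arrange that $\gamma$ meets them in radii. The set $X=D_0\cup\gamma\cup D_1$ has connected complement. Two different lifts of $\gamma$ join the connected set $U\cap H^{-1}(D_0)$ to the connected set $T\cap H^{-1}(D_1)$. So $H^{-1}(X)$ contains a Jordan curve running along both lifts. The image of its inside is a bounded open set with boundary in $X$, and hence lies in $D_0\cup D_1$. This is impossible next to the middle of the lifts.
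\end{proof}

By Lemmas~\ref{dense} and \ref{harnack}, there is $K_1\ge2$ such that
\begin{equation}\label{point}
\sigma(z)\le C\int_{G'\cap\operatorname{Ball}(z,R_1)}\sigma\qquad\text{if }z\notin T\text{ and }M(z)\ge K_1s.
\end{equation}
We now construct $\Gamma$ so that
\begin{equation}\label{length}
L:=\int_{\varphi(\Gamma)}\sqrt\rho\,|dz|\le C\sqrt{sg}.
\end{equation}

If $d<\infty$, take $\Gamma=\{M=K_1s\}$, with $K_1$ so large that this circle avoids $T$. It has length $O(s)$, and bounded length in each ball of radius $R_1$. By \eqref{point} and Fubini's theorem, the integral of $\sigma$ along $\Gamma$ is at most $Cg$. The Cauchy--Schwarz inequality gives \eqref{length}.

If $d=\infty$, this circle crosses $T$, and we make a detour. By \eqref{beta}, there is $Y\asymp s$ such that $M(\beta(\zeta))>K_1s$ whenever $x\ge x_0$ and $|\zeta|\ge Y/2$. Let $\Gamma$ be the outer boundary of
$$\{M\le K_1s\}\cup\beta\big(\{x_0\le x\le Y,\ |y|\le Y\}\big).$$
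For large $K_1$ the two pieces overlap, and $\Gamma$ is a piecewise analytic Jordan curve in $\{K_1s\le M\le Cs^2\}$. The part $\Gamma\setminus T$ lies on the circle and on the left side of the rectangle. By \eqref{beta}, the curve $y\mapsto\beta(x_0+iy)$ has speed $\asymp1$, and bounded length in each ball of radius $R_1$. So the preceding argument applies to $\Gamma\setminus T$.

The rest of $\Gamma$ lies on the other three sides of the rectangle. Let
$$\tau(\zeta)=\rho(\varphi(\beta(\zeta)))\,|(\varphi\circ\beta)'(\zeta)|^2\asymp\sigma(\beta(\zeta))/x^2.$$
On $\{x\ge x_0,\ |\zeta|\ge Y/2\}$, the function $\log\tau$ is subharmonic and $|\nabla\log\tau|\le C/x$. By \eqref{point},
$$\int_{|y|\ge Y}\tau(x_0+iy)\,dy\le Cg.$$
For $x_0\le l\le Y$, consider the square $[x_0,x_0+l]\times[Y,Y+l]$, with center $\zeta_l$. Harmonic measure at $\zeta_l$ has density at most $C/l$ and gives mass $1/4$ to each side. On the boundary of the square,
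$$\log\tau(\zeta)\le\log\tau(\zeta_l)+C+C\log(2l/x),$$
and the last term has bounded integral. Use this bound on the top, bottom and right sides in the sub-mean value inequality. It shows that $\log\tau(\zeta_l)$ exceeds the mean of $\log\tau$ over the left side by at most $C$. By Jensen's inequality, $\tau(\zeta_l)\le Cg/l$.

The gradient bound now gives $\tau(l+iY)\le Cg/l$. In the same way $\tau(l-iY)\le Cg/l$, and then $\tau\le Cg/Y$ on the right side of the rectangle. The three sides contribute at most $C\sqrt{gY}$ to $L$. This proves \eqref{length}.

To finish, we use the isoperimetric inequality of Carleman and Beckenbach--Rad\'o \cite{BR}. It states that a conformal metric with logarithmically subharmonic density on a piecewise smooth closed Jordan domain satisfies $4\pi\,\mathrm{area}\le\mathrm{perimeter}^2$. Consider the metric $\rho(z)|z|^{-2}|dz|^2$ outside $\varphi(\Gamma)$. In the coordinate $1/z$ its density is $\rho(z)|z|^2$. This is bounded near $z=\infty$, by \eqref{mass} and the sub-mean value inequality, so its logarithm extends subharmonically there. Since $|z|\ge1/C$ on $\varphi(\Gamma)$, the perimeter is at most $CL$. The area is therefore at most $Csg$, as required. \qed

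\subsection{The limit of large degree}

\begin{cor}
As $d\to\infty$, the maps $f_{*,d}$ converge to $f_{*,\infty}$ uniformly on compact subsets of the domain of the latter.
\end{cor}

\begin{proof}
The models $B$ converge to the model of infinite degree, locally uniformly on $\DD$ and near $1$. All of them have exactly two attracting petals at $1$. So their Fatou coordinates converge, and so do the maps $H$, after suitable rotations of $\DD$. Every subsequence of $f_{*,d}$ therefore has a limit point $g\in\FF_\infty$. By continuity of the Fatou coordinates, $\cP g=g$. Hence $g=f_{*,\infty}$.
\end{proof}

\section{The convergence in infinite degree is not exponential}

\begin{thm}\label{slow}
If $d=\infty$, then $\delta_n\ge\exp(-Cn^{2/3}\log n)$ for all large $n$.
\end{thm}

\begin{proof}
Take $f_k=f=f_{*,\infty}$ for all $k$, and put $c=c_f$. Define $q_k$ as in \eqref{var}, now with $z_0=\beta(\zeta_0)$ for a large real $\zeta_0$. Constants may depend on $\zeta_0$ unless we say otherwise. Let
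$$Q(\zeta)=q_0(\varphi(\beta(\zeta)))\,\big((\varphi\circ\beta)'(\zeta)\big)^2.$$
We will show that $Q$ has an exposed pole near $\zeta_0+nc$, which prevents it from being very small elsewhere.

\emph{Location of the singularities.} Let $\Delta=\beta(\{|\zeta-\zeta_0|\le1\})$. Consider chains of $f$-successors which end in $T$ at time $n$, of two kinds. Those of the first kind start in $Z$ at some time $\ge0$. Those of the second kind start in $\Delta$ at time $0$, and have a step which is not principal.

Let $l$ be the first time from which such a chain stays in $T$, and let $z'$ be its point at that time. Either $z'$ lies in $Z$, or it is a successor of a point of $Z$, or it is a successor of some $z\in\varphi^{-1}(A)\setminus T$. In the last case $\ixp\Phi(H(z'))=H(z)\notin D$, which keeps $H(z')$ away from $1$. In all cases $\Re\zeta(z')$ is bounded independently of $\zeta_0$. Proposition~\ref{chains} and \eqref{beta} then give $|\zeta(z')|\le C\sqrt{l+1}$.

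The remaining $n-l$ steps are principal. By Lemma~\ref{princ}, the endpoint $\zeta$ satisfies
$$\Re(\zeta-nc)\le x_1,\qquad |\zeta-nc+lc|\le C\sqrt{l+1},$$
with $x_1$ independent of $\zeta_0$. So $\zeta\in nc+\Sigma$, where $\Sigma$ is the intersection of $\{x\le x_1\}$ with a fixed cone whose axis has direction $-c$. We take the half-angle of the cone smaller than both $\pi/4$ and $\pi/2-|\arg c|$.

Take $\zeta_0>x_1+10$ and large. On $\{x>x_0\}\setminus(nc+\Sigma)$, all the branches in the sum defining $Q$ are holomorphic, and Lemma~\ref{harnack} applies. Only one branch can take values in $\varphi(\Delta)$, namely the one which undoes $n$ principal steps. Near $\zeta_0+nc$ it is uniformly close to $\zeta\mapsto\zeta-nc$. Consequently $|Q|\le C\tau$ outside the disk $\Delta_n=\{|\zeta-\zeta_0-nc|\le2\}$, where $\tau$ is the density of $\rho_0$ in the coordinate $\zeta$. In $\Delta_n$, the function $Q$ has exactly one pole, which is simple and has residue bounded away from zero. On the concentric circle $\gamma_n$ of radius $4$ we thus have
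\begin{equation}\label{big}
\max_{\gamma_n}|Q|\ge1/C.
\end{equation}

\emph{Upper bounds.} Let $K$ be large. Let $U_n$ be the set $\{x>x_0+1,\ |\zeta|<3Kn\}$, with the closed $1$-neighborhoods of $nc+\Sigma$ and $\Delta_n$ removed. Its boundary contains
$$I_n=\{x_0+1+iy:\ Kn\le y\le2Kn\}.$$
By \eqref{point}, $\sigma_0\le C$ within any fixed distance of $\beta(I_n)$. Every point of $U_n$ is joined to $I_n$ by $O(\log n)$ overlapping disks whose doubles lie in $\{x>x_0\}\setminus(nc+\Sigma)$. Lemma~\ref{harnack} gives
\begin{equation}\label{poly}
|Q|\le n^C\quad\text{on }U_n.
\end{equation}

By the three circles theorem, $|\varphi_{\cP^{n-1}g}(z_0)-\varphi(z_0)|\le C\delta_{n-1}^{\varepsilon}$ for all $g\in\FF_\infty$, with a fixed $\varepsilon>0$. Apply this to $g=f^{t\mu}$ with $\|\mu\|_\infty\le1$ and $|t|<1$. Cauchy's estimate and \eqref{var} bound the integral of $|q_1|$ over $\CC\setminus W$. The counting used for \eqref{mass} then gives
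$$\int_G|q_0|\le\int_{\CC\setminus W}|q_1|\le C\delta_{n-1}^\varepsilon.$$
By Lemma~\ref{dense}, $G'$ fills a definite part of a ball of fixed radius about each point of $\beta(I_n)$. Apply the sub-mean value inequality to $\log|\varphi^*q_0|$ on this ball, in a M\"obius coordinate centered at the point. Use Jensen's inequality on $G'$, and the bound $\sigma_0\le C$ on the rest. For a smaller $\varepsilon>0$ we obtain
\begin{equation}\label{small}
|Q|\le C\delta_{n-1}^\varepsilon\quad\text{on }I_n.
\end{equation}

\emph{Conclusion.} The domain $U_n$ contains a circular sector of opening $3\pi/2$ and radius $\asymp n$, whose axis has direction $c$ and whose vertex is at bounded distance from $\gamma_n$. Rescaling by $1/n$ shows that the harmonic measure of $I_n$ in $U_n$ is bounded below on the middle part of the arc of this sector. It is therefore at least $n^{-2/3}/C$ on the axis at distance $1$ from the vertex. By Harnack's inequality the same holds on $\gamma_n$. The two constants theorem, with \eqref{big}, \eqref{poly} and \eqref{small}, gives
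$$-C\le C\log n+C^{-1}n^{-2/3}\log\delta_{n-1},$$
which is the assertion.
\end{proof}

\section{The domain of the fixed point for $d\ge3$}

\begin{thm}\label{pinch}
For $3\le d\le\infty$, the domain of $f_{*,d}$ is not a Jordan domain.
\end{thm}

For $d=2$, the numerical part of \cite{LY} locates the tip of the tail of the immediate basin as a fixed point of an inverse branch. In degree $d$ there are $d-1$ tails. We show that one branch fixes all of their tips, which prevents the tips from being distinct.

\begin{proof}
Let $f=f_{*,d}$, and suppose that the bounded domain $W$ is Jordan. Then $\tilde\varphi$ extends continuously and injectively to $\HH\cup\RR$.

\emph{The tails in the model.} Let $\ell_j$ be the lifts under $h$ of the ray $-1+i\RR_{>0}$ which start in $\tilde T$. Number them by $\ZZ/d\ZZ$, or by $\ZZ$ if $d=\infty$, so that one turn around $-1$ raises the index by one. By Lemma~\ref{cover}(b), the curves $\Psi_B(\ell_j)$ are the preimages under $B$ of $\chi_B(i\RR_{>0})$. They land at the distinct points $b_j$ of $B^{-1}(1)$. Choose the numbering with $b_0=1$.

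For $j\ne0$, the point $b_j$ is outside the closure of the singular orbits of $B$. The inverse branch of $\Psi_B$ therefore extends across it. So $\ell_j$ lands at a real point $p_j$ with $\Psi_B(p_j)=b_j$, and these points are distinct. If $d=\infty$, then $p_j=\omega(\pm2\pi ij)$ for large $j$, and so $p_j\to\omega(\infty)\in\RR$.

Let $U_j(y)$ be the component of $\{\Im h>y\}$ containing the end of $\ell_j$. Near $p_j$ the map $B\circ\Psi_B$ is conformal. For large $y$ it sends $U_j(y)$ onto $\chi_B(\{\Im w>y\})$, which shrinks to $1$ as $y\to\infty$. Hence $U_j(y)$ shrinks to $p_j$.

\emph{Invariance of the tips.} The curves $\ixp(\ell_j)$ are the lifts under $H$, starting in $T$, of the segment from $1$ to $0$. By \eqref{chi}, the curves $\Theta(\ell_j)$ are the corresponding lifts of the arc $\gamma=\chi_f(i\RR_{>0})$, in the same cyclic order. Any two simple arcs from $1$ to $0$ in $\CC$ are isotopic relative to $\{0,1,\infty\}$. Lifting an isotopy matches the two families by a shift of the index.

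One lift of $\gamma$, namely $\varphi^{-1}(\chi_f(-1+i\RR_{>0}))$, ends at $0$. So one of the curves $\ixp(\ell_j)$ ends at $0$, and it can only be $\ixp(\ell_0)$. Then $\Theta(\ell_0)$ also ends at $0$, and the shift is trivial.

Let $\tilde\Theta:\HH\to\HH$ be the lift of $\Theta$ which maps $\tilde T$ into itself. Lift the same isotopy by $H\circ\ixp$. It shows that, for $j\ne0$, the curve $\tilde\Theta(\ell_j)$ eventually lies in each $U_j(y)$. This curve therefore lands at $p_j$.

Put $t_j=\tilde\varphi(p_j)$. We have
$$\Psi\circ\tilde\varphi=\ixp\circ\,\tilde\varphi\circ\tilde\Theta.$$
So a branch $\nu$ of $\Psi^{-1}\circ\ixp$, defined first on $\tilde\varphi(\tilde\Theta(\tilde T))$, continues along each curve $\tilde\varphi(\tilde\Theta(\ell_j))$ and maps it to $\tilde\varphi(\ell_j)$. Since $\ixp t_j\notin P_f$, it extends across the endpoint, and
$$\nu(t_j)=t_j\qquad(j\ne0).$$

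\emph{A single branch.} Join $\tilde\Theta(\ell_1)$ and $\tilde\Theta(\ell_j)$, $j\ne0,1$, inside $\tilde\Theta(\tilde T)$ to form a crosscut of $\HH$. Together with the real interval between $p_1$ and $p_j$, it bounds a compact region $X$. On the crosscut, $\Re(\Phi\circ\varphi\circ\ixp)<-1/2$. The crosscut thus avoids all lifts of the curve $\chi_f([0,\infty))$, which contains the orbit of $1$. These lifts rise to $+i\infty$, so they avoid $X$. By the monodromy theorem, continuing $\nu$ along the image of the interval gives the same germ at $t_j$ as continuing it along the image of the crosscut.

The domain $\Omega=\ixp^{-1}\big(\CC\setminus\varphi(\{M\le s\})\big)$ is simply connected and contains $\tilde\varphi(\RR)$. For large $s$ its projection avoids $P_f$. We conclude that a single branch $\nu:\Omega\to\CC$ of $\Psi^{-1}\circ\ixp$ fixes all the points $t_j$, which are distinct.

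If $d=\infty$, these points accumulate at $\tilde\varphi(\omega(\infty))\in\Omega$, so $\nu$ is the identity. If $d<\infty$, the set $\{M\le s\}$ is closed under taking successors, by the proof of Proposition~\ref{chains}. Hence $\nu(\Omega)\subset\Omega$. Since $d\ge3$, the map $\nu$ has two fixed points, and by the Schwarz lemma it is again the identity. But $\Omega$ contains a lower half-plane, whereas $\nu(\Omega)\subset\{|\Im w|<y_0\}$ by \eqref{sepal}. This contradiction proves the theorem.
\end{proof}

\end{document}
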